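\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\g}{\mathfrak g}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Representations of affine vertex operator algebras of type $A$]
{Representations of affine vertex operator algebras of type $A$ at all non-critical levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the annihilating ideal, in the universal affine vertex operator algebra of type $A_l^{(1)}$, of every irreducible highest weight module of level $k=-l-1+p/q$. It depends only on a partition of $l+1$ which is read off from the highest weight. As a consequence we classify the irreducible modules in the category $\mathcal O$ for the simple vertex operator algebra $L_k(\mathfrak{sl}_{l+1})$, in every rank and at every such level. We do the same for all quotients by Adamovi\'c's determinantal singular vectors of type $A$. We also compute the associated variety of $L_k(\mathfrak{sl}_{l+1})$. At integer levels this proves the conjecture of Shan, Yan and Zhao in type $A$.
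\end{abstract}

\maketitle

\section{Introduction}

Let $\hat\g$ be the affine Lie algebra of type $A_l^{(1)}$, and put $N=l+1$. For $k\ne -N$ the vacuum module $V^k$ of level $k$ is a vertex operator algebra, and so is its quotient by any proper submodule. The smallest of these quotients is the simple vertex operator algebra $L_k$. The first question about a quotient is which irreducible highest weight $\hat\g$--modules are modules for it. By \cite{GK}, $V^k$ is itself simple unless
\begin{equation}\label{level}
\kappa:=k+N=p/q \qquad\text{with coprime } p,q\in\N,
\end{equation}
so only these levels have to be considered.

For admissible levels, that is for $p\ge N$, the answer for $L_k$ is due to Adamovi\'c and Milas \cite{AM} if $N=2$, and to Arakawa \cite{Ar2} in general. Adamovi\'c and Per\v se \cite{AP} considered a series of quotients $V_{l,n}$ of level $n-2$, defined for $l\ge3$ by the determinantal singular vectors of \cite{A}. They classified the irreducible modules in the category $\mathcal O$ when $n=1$ or $l=2$, by solving polynomial equations coming from Zhu's algebra. Further non-admissible cases were treated later, among them $L_{-m}(\mathfrak{sl}_{2m})$ in \cite{ArM}, $L_{-5/2}(\mathfrak{sl}_4)$ in \cite{APV}, and $L_k(\mathfrak{sl}_3)$ in \cite{JS}. Recently the weights of the generators of the maximal ideal were found at all levels \cite{J,JSW}, and the quasi-lisse algebras $L_k$ were classified \cite{ADS}. As far as we know, the irreducible modules and the associated variety of $L_k$ have not been determined for general $N$ and $p<N$.

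In this paper we solve both problems. Write a highest weight $\mu$ in coordinates as $\mu+\rho=x=(x_1,\dots,x_N)$. Call a set $S\subset\{1,\dots,N\}$ \emph{admissible for $x$} if
\begin{equation}\label{adm}
x_i-x_j\in\{\,r-s\kappa \mid r=1,\dots,p-1,\ s=0,\dots,q-1\,\}\quad\text{for all } i<j \text{ in } S.
\end{equation}
Define the \emph{shape} $\lambda(x)=(\lambda_1,\lambda_2,\dots)$ by
\begin{equation}\label{shape}
\lambda_1+\dots+\lambda_j=\text{the largest size of a union of $j$ admissible sets}.
\end{equation}
It is a partition of $N$ with parts at most $p$. We prove that the ideal of $V^k$ which annihilates the irreducible module of highest weight $\mu$ depends only on $\lambda(x)$. It is the kernel of a parabolic Wakimoto homomorphism, and it increases strictly with $\lambda(x)$ in the dominance order (Theorems \ref{t-ann} and \ref{t-order}). It follows that the module is an $L_k$--module if and only if
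\[
\lambda(x)=(p,\dots,p,b),\qquad 0\le b<p
\]
(Theorem \ref{t-simple}). For the quotient by the $n$-th power of an $m\times m$ determinant, the condition is $\lambda_1\ge N-m+1$ (Theorem \ref{t-det}). The case $m=2$ extends the classification in \cite{AP} to all $l$ and $n$.

We then express the associated variety of any quotient of $V^k$ through the shapes of its modules (Theorem \ref{t-var}). For $L_k$ and $q=1$ the result is the sheet closure conjectured by Shan, Yan and Zhao \cite{SYZ1}. Rational levels are the subject of their later conjecture \cite{SYZ2}.

The main step moves a weight through its Kazhdan--Lusztig left cell, without changing the annihilator, until its coordinates fall into two distant groups. One group can then be shifted by a generic complex number. After finitely many such steps the module becomes a Wakimoto module.

Several ideas come from earlier work. The use of left cells imitates the theory of primitive ideals of Joseph and Vogan (cf.\ \cite{V}). A description of $L_k$--modules by affine cells is conjectured in \cite{SYZ3}, under a hypothesis which in type $A$ means $p\ge N$. We also recall that G.~Dhillon and J.~Faergeman have announced work relating $L_k$--modules to cells; we have not seen a text. Ideals of $V^k$ are related to tensor ideals of quantum tilting modules in \cite{C}, and our ideals are analogous to the prime tensor ideals obtained from Levi subalgebras in \cite{CEO}. Parabolic Wakimoto homomorphisms were used to detect semisimple points of associated varieties in \cite{ADS}.

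We write $\N=\{1,2,\dots\}$ and $\Z_+=\N\cup\{0\}$. Partitions are ordered by dominance, and $\lambda^t$ is the transpose of $\lambda$.

\section{Affine vertex operator algebras and annihilating ideals}

Let $\g=\mathfrak{sl}_N$, $N\ge2$, with matrix units $E_{ij}$, Cartan subalgebra $\mathfrak h$, positive roots $\Delta_+$ and simple coroots $h_1,\dots,h_l$. Let $\alpha_0,\dots,\alpha_l$ be the simple roots of $\hat\g$, and let $\delta$ be their sum. The level is always as in (\ref{level}). The algebra $V^k$ is denoted by $N_l(k,0)$ in \cite{AP}. Its ideals are its $\hat\g$--submodules, and its weak modules are the restricted $\hat\g$--modules of level $k$ (cf.\ \cite{FZ,LL}). We write $Y(a,z)=\sum a_nz^{-n-1}$.

For $x\in\C^N$ let $M(x)$ and $L(x)$ be the Verma module and the irreducible module of level $k$ whose highest weight $\mu$ satisfies
\[
\mu(h_i)=x_i-x_{i+1}-1,\qquad 1\le i\le l.
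\]
Let $V(x)$ be the top component of $L(x)$. These modules depend only on $x$ modulo constant vectors, and scalar products of vectors are computed after projecting to the hyperplane $\sum x_i=0$. We put $\rho=(N,\dots,1)$, so that $L(\rho)=L_k$.

Characters are taken with respect to $\mathfrak h$ and the Sugawara operator $L(0)$, which acts on $V(x)$ by $(|x|^2-|\rho|^2)/2\kappa$. Define integers $c_y(x)$ by
\[
\ch L(y)=\sum_x c_y(x)\ch M(x).
\]
Let $\Ann(x)$ be the ideal of all $a\in V^k$ such that $Y(a,z)=0$ on $L(x)$. For an ideal $I$ put
\[
Z(I)=\{x\in\C^N\mid I\subset\Ann(x)\}.
\]
The irreducible weak $V^k/I$--modules in the category $\mathcal O$ are the $L(x)$ with $x\in Z(I)$.

\begin{lemma}\label{l-closed}
Let $x(t)$, $t\in\C$, be an affine line in $\C^N$, and suppose that $\Ann(x(t))=I$ for infinitely many $t$. Then $\Ann(x(t))\supset I$ for all $t$, with equality for all but countably many $t$.
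\end{lemma}
\noindent{\bf Proof:}
Let $v$ be the highest weight vector of $L(x)$, and let $v^*$ be the linear form taking the coefficient of $v$. The number $\phi_a(x)=\sum_nv^*(a_nv)$ is linear in $a\in V^k$ and polynomial in $x$.

An ideal $I'$ annihilates $L(x)$ if and only if $\phi_a(x)=0$ for all $a\in I'$. Indeed, the span of the modes of $I'$ is stable under commutators with $\hat\g$. So the condition gives $v^*(u\,a_n\,u'v)=0$ for all $u,u'\in U(\hat\g)$ and $a\in I'$, and $L(x)$ is irreducible. Hence $Z(I)$ is Zariski closed, which is the first claim.

In particular, $a\in\Ann(x)$ if and only if $\phi_{ua}(x)=0$ for all $u\in U(\hat\g)$. In each conformal weight, $\Ann(x(t))$ is therefore the solution space of a linear system with finitely many unknowns and with coefficients polynomial in $t$. Its dimension is minimal for all but finitely many $t$. This gives the second claim. \qed

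\medskip
For $1\le i\le l$ let $s_i$ interchange $x_i$ and $x_{i+1}$, and put
\[
\pi x=(x_N+\kappa,x_1,\dots,x_{N-1}).
\]
The next lemma uses Arkhipov's twisting functors (cf.\ \cite{AS}). For localization of modules over affine vertex algebras see also \cite{KR}.

\begin{lemma}\label{l-twist}
Let $y\in\C^N$ and $1\le i\le l$.
\begin{enumerate}
\item $\Ann(\pi y)=\Ann(y)$.
\item If $y_i-y_{i+1}\notin\N$, there is a module $T_iL(y)$ in the category $\mathcal O$ which is annihilated by $\Ann(y)$ and has character $\sum_xc_y(x)\ch M(s_ix)$.
\item If $y_i-y_{i+1}\notin\Z$, then $\Ann(s_iy)=\Ann(y)$.
\end{enumerate}
\end{lemma}
\noindent{\bf Proof:}
(1) The module $L(\pi y)$ is the twist of $L(y)$ by a rotation of the Dynkin diagram. Such a twist is composed of an inner automorphism of $\g$ and a spectral flow $Y(a,z)\mapsto Y(\Delta(h,z)a,z)$, where Li's operator $\Delta(h,z)$ is built from the modes $h(n)$, $n\ge0$ (see \cite{Li}). Both operations are invertible and preserve every ideal.

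(2) Put $L=L(y)$ and $f=E_{i+1,i}(0)$. The vectors killed by a power of $f$ form a submodule which does not contain the highest weight vector. So $f$ is injective on $L$, and $L$ embeds in its Ore localization $L_f$. Consider the identity
\[
a_nf^{-1}=\sum_{j\ge0}f^{-j-1}(f^ja)_n,
\]
in which the sum is finite. For $a\in\g$ it shows that $L_f$ is restricted. Thus $L_f$ is a $V^k$--module, the identity holds for all $a\in V^k$, and $\Ann(y)$ annihilates $L_f$.

Let $T_iL$ be the twist of $L_f/L$ by an inner automorphism of $\g$ representing $s_i$. Since $L$ is free over $\C[f]$,
\[
\ch T_iL=s_i(\ch L/fL)\sum_{j\ge1}e^{-j\alpha_i},\qquad \ch L/fL=(1-e^{-\alpha_i})\ch L .
\]
With $M(x)$ in place of $L$, the first expression equals $\ch M(s_ix)$. This proves the character formula. It also shows that $\ch T_iL\le\ch M(s_iy)$, with equality in the highest weight. So $T_iL$ lies in $\mathcal O$ and has $L(s_iy)$ as a subquotient.

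(3) Apply the last sentence to $y$ and to $s_iy$. \qed

\section{Weights and cells in type $A_l$}

We call $\pi$, and $s_i$ applied to a vector with $x_i-x_{i+1}\notin\Z$, the \emph{elementary moves}. They preserve $\Ann(x)$.

A vector $x=(y^1,\dots,y^e)$ is \emph{in block form} if entries of the same block $y^j$ are congruent modulo $\Z$, while entries of different blocks are not congruent modulo $\frac1q\Z$. We compare entries of one block by the sign of their difference. The vector is \emph{split} if, in addition, every block $y=(y_1,\dots,y_n)$ satisfies
\begin{equation}\label{alcove}
y_1>y_2>\dots>y_n>y_1-p .
\end{equation}
In that case the admissible sets are the subsets of the blocks, so the shape consists of the lengths of the blocks.

Extend $x\in\C^N$ to a sequence indexed by $\Z$ by $x_{i+N}=x_i-\kappa$. An \emph{inversion} of $x$ is a pair of integers $i<j$ with $x_j-x_i\in\Z_+$.

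\begin{lemma}\label{l-moves}
\hfill
\begin{enumerate}
\item For $1\le i<j\le N$, the set $\{i,j\}$ is admissible if and only if $x_i-x_j\in\frac1q\Z$ and no inversion has residues $\{i,j\}$ modulo $N$.
\item Elementary moves preserve the shape.
\item Elementary moves bring every vector to block form. In block form they allow us to permute the blocks, and to replace a block $y$ by $\tau y=(y_n+p,y_1,\dots,y_{n-1})$.
\end{enumerate}
\end{lemma}
\noindent{\bf Proof:}
(1) Suppose that $x_i-x_j\in\frac1q\Z$, and write it uniquely as $r-s\kappa$ with $r,s\in\Z$ and $0\le s<q$. Then $x_i-x_{j+tN}$ is an integer exactly for $t=s+qu$, $u\in\Z$, and its value is $r+pu$. Also $i<j+tN$ exactly when $u\ge0$. So there is no inversion if and only if $0<r<p$.

(2) The move $\pi$ shifts the indices. The move $s_i$ changes the relative order only of the pairs $(i+tN,i+1+tN)$, and these are inversions neither before nor after it. Now use (1).

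(3) Collect the entries into groups according to their classes modulo $\frac1q\Z$. The groups can be put in any order. Put a group $y$ last, apply $\pi$, and move the new first entry back to its group. This replaces $y$ by $(y_n+\kappa,y_1,\dots,y_{n-1})$; call it a turn.

Fix $c$ in the class of the group and write $y_i\in c-m_i\kappa+\Z$ with $0\le m_i<q$. Neighbours with different $m_i$ may be interchanged, so we can arrange that $m_1\le\dots\le m_n$. If $m_n>0$, a turn lowers $\sum m_i$. Repeating this, we reach block form.

To obtain $\tau y$, make $q$ turns, and after each of the first $q-1$ move the new entry to the end of the group. \qed

\medskip
Let $W_n$ be the affine symmetric group. It consists of the bijections $w:\Z\to\Z$ with $w(i+n)=w(i)+n$ and $\sum_{i=1}^n(w(i)-i)=0$. For $n\ge2$ its simple reflections are $s_0,\dots,s_{n-1}$. Let
\[
C_w=\sum_uP_{u,w}(1)\,u\in\Z[W_n]
\]
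be the Kazhdan--Lusztig basis \cite{KL}. The preorder $\le_L$ is generated by the relations $w\le_Lv$ for which $C_w$ occurs in $(1+s)C_v$, with $s$ a simple reflection. If $w\ne v$, such an occurrence forces $sw<w$. The elements $w$ and $sw$ are always comparable.

Order $\Z/n\Z$ by setting $\bar i\prec\bar j$ if there are representatives $i<j$ with $w^{-1}(i)>w^{-1}(j)$. Define $\lambda(w)$ as in (\ref{shape}), with antichains in place of admissible sets. By Greene's theorem \cite{G}, $\lambda(w)$ is a partition. Its transpose is defined in the same way by chains, and is the partition which Lusztig attaches to $w$.

\begin{proposition}\label{p-cells}
\hfill
\begin{enumerate}
\item The elements of a left cell have the same right descent set.
\item If $w\le_Lv$ and $w,v$ lie in one two-sided cell, then they lie in one left cell.
\item The two-sided cells of $W_n$ are the fibres of $w\mapsto\lambda(w)$.
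\item Every left cell other than $\{1\}$ is infinite.
\end{enumerate}
\end{proposition}
\noindent{\bf Proof:}
Part (1) is \cite[Proposition 2.4]{KL}, part (2) is contained in \cite[Corollary 1.9]{Lu2}, and part (3) is the theorem of Lusztig and Shi \cite{Lu1,Sh}. Part (4) is also known, and we recall the reason.

Let $\mathbf c\ne\{1\}$ be a two-sided cell. Its partition $\lambda$ has at least two parts. Cut $\{1,\dots,n\}$ into intervals of lengths $\lambda_j$, choose distinct integers $m_j$ with $\sum\lambda_jm_j=0$, and put $w(i)=i+nm_j$ on the $j$-th interval. Then $\lambda(w)=\lambda$, so $\mathbf c$ is infinite.

Now use Lusztig's asymptotic ring, with product $t_xt_y=\sum\gamma_{x,y,z}t_{z^{-1}}$ (see \cite[\S\S1--3]{Lu2}). Let $\Gamma\subset\mathbf c$ be a left cell and let $w\in\mathbf c$. The right cell of $w$ contains some $u\in\Gamma$. Then $t_{u^{-1}}t_w\ne0$, so $\gamma_{u^{-1},w,v}\ne0$ for some $v$, and necessarily $v\in\Gamma$. By the cyclic symmetry of $\gamma$, the element $t_{w^{-1}}$ occurs in $t_vt_{u^{-1}}$. If $\Gamma$ were finite, this would leave finitely many possibilities for $w$. \qed

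\medskip
Extend a block $y$ of length $n$ by $y_{i+n}=y_i-p$, and let $W_n$ act by $(wy)_i=y_{w^{-1}(i)}$. We can write $y=w\xi$ uniquely, where the sequence $\xi$ is weakly decreasing and $w$ is longest in its coset modulo the stabilizer of $\xi$. We call this the \emph{normal expression} of $y$. For $i<j$ we then have
\begin{equation}\label{inv}
y_i\le y_j\iff w^{-1}(i)>w^{-1}(j).
\end{equation}
By Lemma \ref{l-moves}(1), applied with $n,p$ in place of $N,\kappa$, the shape of $y$ is $\lambda(w)$. Its parts are at most $p$, because the entries in an admissible set are distinct and differ by less than $p$. The shape of a vector in block form is the union of the shapes of its blocks. Hence the shapes of vectors in $\C^N$ form the set
\[
\mathcal P=\{\text{partitions of $N$ with all parts at most } p\}.
\]

For a vector in block form with block lengths $n_j$, the integral Weyl group is $W=\prod W_{n_j}$, acting as above. Let $w\xi$ be the blockwise normal expression of the vector, and let $C_w^*:\Z[W]\to\Z$ take the coefficient of $C_w$. The character formula of Kashiwara and Tanisaki \cite[Theorem 1.1]{KT} and its inverse read
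\begin{equation}\label{KT}
\ch L(w\xi)=\sum_{u\in W}C_w^*(u)\ch M(u\xi),\qquad [M(u\xi):L(w\xi)]=P_{u,w}(1).
\end{equation}

\begin{lemma}\label{l-left}
Let $(y,z)$ be in block form, where $y$ is the first block, of length $n\ge2$, with normal expression $y=w\xi$.
\begin{enumerate}
\item If $v$ lies in the left cell of $w$, then $v\xi$ is a normal expression, and $(v\xi,z)$ has the same shape and the same annihilator as $(y,z)$.
\item If $1\le i<n$ and $\lambda(s_iy)=\lambda(y)$, then $\Ann(s_iy,z)=\Ann(y,z)$.
\end{enumerate}
\end{lemma}
\noindent{\bf Proof:}
(1) The claims about the expression and the shape follow from Proposition \ref{p-cells}(1),(3). Two elements of a left cell are joined, in both directions, by chains of generating relations inside that cell. So it is enough to show that
\[
\Ann(w\xi,z)\subset\Ann(v\xi,z)
\]
when $w\ne v$ lie in one left cell and $C_w$ occurs in $(1+s_i)C_v$.

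Conjugation by $\tau$ permutes the simple reflections cyclically, and $\tau$ preserves annihilators. We may therefore assume that $1\le i<n$. Since $s_iw<w$, relation (\ref{inv}) gives $y_i\le y_{i+1}$, so Lemma \ref{l-twist}(2) applies. By (\ref{KT}),
\[
[T_iL(w\xi,z):L(v\xi,z)]=\sum_{u\in W_n}C_w^*(u)P_{s_iu,v}(1)=C_w^*(s_iC_v)\ne0 .
\]
Thus $\Ann(w\xi,z)$ annihilates $L(v\xi,z)$.

(2) We may assume that $y_i\ne y_{i+1}$. Then $(s_iw)\xi$ is the normal expression of $s_iy$. By Proposition \ref{p-cells}(2),(3), the elements $w$ and $s_iw$ lie in one left cell. \qed

\begin{proposition}\label{p-split}
Every $x\in\C^N$ has the same shape and the same annihilator as some split vector.
\end{proposition}
\noindent{\bf Proof:}
We may assume that $x$ is in block form. If it is not split, we shall increase the number of blocks while keeping the shape and the annihilator. This suffices, since there are at most $N$ blocks.

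Write $x=(y,z)$, where the block $y=w\xi$ violates (\ref{alcove}). Then $w\ne1$, so the left cell of $w$ is infinite. The blocks $v\xi$, for $v$ in this cell, are distinct. They have entries in $y_1+\Z$ and a fixed sum. So the difference between the largest and the smallest entry is unbounded.

By Lemma \ref{l-left}(1) we may therefore assume that the entries of $y$ fall into two non-empty groups, every entry of the upper group exceeding every entry of the lower group by at least $p$. Two entries from different groups never form an admissible pair, in whichever order they stand. Interchanging two such neighbours preserves the shape, and hence the annihilator, by Lemma \ref{l-left}(2). So we may assume that $y=(y',y'')$, where $y'$ is the lower group.

A power of $\tau$ takes $(y',y'')$ to $(y''+p,y')$. Interchanges of the same kind take this to $(y',y''+p)$. By iteration,
\[
\Ann(y',y''+t,z)=\Ann(x)\qquad\text{for all } t\in p\Z_+ .
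\]
By Lemma \ref{l-closed} this holds for all but countably many $t\in\C$. Choose such a $t$ for which the entries of $y''+t$ lie in a new class modulo $\frac1q\Z$. The resulting vector is in block form, has one more block, and has the same admissible sets as $(y',y'',z)$. \qed

\section{Wakimoto modules and the ideals $J_\lambda$}

Let $N=n_1+\dots+n_e$. Let $\mathfrak l\subset\g$ be the corresponding block diagonal subalgebra and $\mathfrak z$ its centre. Let $\mathfrak u$ and $\mathfrak u^-$ be the upper and lower nilradicals. Denote by $\mathcal D$ the $\beta\gamma$ vertex algebra with one pair of generators, of conformal weights $1$ and $0$, for each root of $\mathfrak u$. Denote by $\mathcal H$ the Heisenberg vertex algebra of $\mathfrak z$ with the form $\kappa(\cdot,\cdot)$. The parabolic Wakimoto realization (\cite{dBF}, \cite[\S6.3]{F}) is a homomorphism
\begin{equation}\label{wak}
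\Phi:V^k\longrightarrow \widetilde F=\mathcal D\otimes\mathcal H\otimes\bigotimes_jV^{\kappa-n_j}(\mathfrak{sl}_{n_j})
\end{equation}
which preserves $\mathfrak h$--weights and conformal weights. Factors with $n_j=1$ are trivial. All the affine factors have the same shifted level $\kappa$.

Cut $x\in\C^N$ into pieces $y^j$ of lengths $n_j$, and put
\[
\mathcal W(x)=\mathcal D\otimes\mathcal H_x\otimes\bigotimes_jL(y^j).
\]
The Fock module $\mathcal H_x$ is chosen so that $\mathcal W(x)$ has the same highest weight as $L(x)$. Then $L(x)$ is a subquotient of the $\hat\g$--module $\mathcal W(x)$.

Suppose that every piece has integer differences and satisfies (\ref{alcove}). Then $n_j\le p$, so the level $\kappa-n_j$ is admissible. The highest weight of $L(y^j)$ is admissible, with the same integral root system as the vacuum weight. By the main theorem of \cite{Ar2}, such a module is a module for the simple quotient. Hence $\mathcal W(x)$ is a module for
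\[
F=\mathcal D\otimes\mathcal H\otimes\bigotimes_jL_{\kappa-n_j}(\mathfrak{sl}_{n_j}).
\]
Let $\ch'$ denote the character divided by its highest term. Put $\mathbf M=\ch'M(x)$, which does not depend on $x$. Formula (\ref{KT}) with $w=1$ has coefficients $\sgn(u)$. Applying it to each $L(y^j)$, we get
\begin{equation}\label{chW}
\ch'\mathcal W(x)=\mathbf M\prod_j\Theta_{y^j},\qquad
\Theta_y=\sum_{u\in W_n}\sgn(u)\,e^{\,uy-y-\frac{|uy|^2-|y|^2}{2\kappa}\delta}.
\end{equation}
Here $\mathcal D\otimes\mathcal H_x$ supplies the factors of $\mathbf M$ which do not come from the $\mathfrak{sl}_{n_j}$.

For $\lambda\in\mathcal P$ let $F_\lambda$ be the algebra $F$ with $n_j=\lambda_j$, and define
\[
J_\lambda=\ker(V^k\to F_\lambda).
\]

\begin{theorem}\label{t-ann}
For every $x\in\C^N$ we have $\Ann(x)=J_{\lambda(x)}$.
\end{theorem}
\noindent{\bf Proof:}
Let $\lambda=\lambda(x)$. By Proposition \ref{p-split} and Lemma \ref{l-moves} we may assume that $x$ is split, with blocks of lengths $\lambda_1,\lambda_2,\dots$. Formulas (\ref{KT}) and (\ref{chW}) give $\ch' L(x)=\ch'\mathcal W(x)$, so $L(x)\cong\mathcal W(x)$. The vertex algebra $F_\lambda$ is a tensor product of simple vertex algebras of countable dimension, and is therefore simple. So it acts faithfully on $\mathcal W(x)$. \qed

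\medskip
We postpone the proof of the next lemma to Section \ref{s-growth}.

\begin{lemma}\label{l-growth}
If $\lambda,\mu\in\mathcal P$ and $J_\lambda\subset J_\mu$, then $\sum\lambda_j^3\le\sum\mu_j^3$.
\end{lemma}

\begin{theorem}\label{t-order}
If $\lambda,\mu\in\mathcal P$ and $\lambda<\mu$, then $J_\lambda\subsetneq J_\mu$.
\end{theorem}
\noindent{\bf Proof:}
The order on $\mathcal P$ is generated by the operation of replacing two parts $a\ge b$ by $a+1$ and $b-1$, where $a<p$. So let $\mu$ arise from $\lambda$ in this way. Choose a split vector $z$ with irrational entries whose block lengths are the remaining parts, and put
\[
x(t)=(a,\dots,2,1,\ t+b-1,\dots,t+1,t,\ z).
\]
For all but countably many $t$ this vector is split of shape $\lambda$. Lemma \ref{l-closed} gives $J_\lambda\subset\Ann(x(0))$.

The first block of $x(0)$ is $(a,\dots,1,b-1,\dots,0)$. It is a union of two admissible sets, it contains the admissible subsequence $(a,\dots,1,0)$, and it has only $a+1$ distinct entries. So its shape is $(a+1,b-1)$, and $\Ann(x(0))=J_\mu$.

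Finally, $(a+1)^3+(b-1)^3>a^3+b^3$, so Lemma \ref{l-growth} excludes $J_\mu\subset J_\lambda$. \qed

\begin{corollary}\label{c-any}
For every ideal $I$ of $V^k$, the set $\mathcal P(I)=\{\lambda\in\mathcal P\mid I\subset J_\lambda\}$ is closed upwards in $\mathcal P$, and
\[
Z(I)=\{x\mid\lambda(x)\in\mathcal P(I)\}.
\]
In particular, $Z(I)$ is a finite union of affine subspaces, and at a given level only finitely many sets $Z(I)$ occur.
\end{corollary}

\section{Simple vertex operator algebras of type $A_l^{(1)}$ with levels $-l-1+p/q$}

Write $N=ap+b$ with $0\le b<p$. The partition $(p^a,b)$ is the greatest element of $\mathcal P$.

\begin{theorem}\label{t-simple}
The irreducible weak $L_k$--modules in the category $\mathcal O$ are exactly the modules $L(x)$ with $\lambda(x)=(p^a,b)$. Equivalently, they are the $L(x)$ for which
\begin{enumerate}
\item there are $a$ disjoint admissible sets with $p$ elements each, and
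\item $\{1,\dots,N\}$ is a union of $a+1$ admissible sets.
\end{enumerate}
Their highest weights form a finite union of affine subspaces of $\mathfrak h^*$, and this union has dimension $\lceil N/p\rceil-1$.
\end{theorem}
\noindent{\bf Proof:}
The maximal ideal of $V^k$ is $\Ann(\rho)$. Any interval of at most $p$ indices is admissible for $\rho$, so $\lambda(\rho)=(p^a,b)$. By Theorem \ref{t-ann} the maximal ideal is $J_{(p^a,b)}$. By Theorem \ref{t-order} it is contained in no other $J_\lambda$. This proves the first claim.

Conditions (1) and (2) say that $\lambda_1+\dots+\lambda_a=ap$ and $\lambda_1+\dots+\lambda_{a+1}=N$. For the last claim, the indices are covered by $\lceil N/p\rceil$ admissible sets, which bounds the dimension from above. The split vectors attain this bound. \qed

\begin{remark}
For $p\ge N$ this is Arakawa's theorem, part of which was used above. For $N=4$ and $k=-5/2$ we obtain sixteen lines, as in \cite{APV}. For $N=5$ and $k=-2$ we obtain twenty planes: the vector $x$ must have a subsequence $(c+2,c+1,c)$, and the other two entries must form a subsequence $(c'+1,c')$ or $(c'+2,c')$. If $x$ has integer entries, its shape does not depend on $q$. So the highest weights of the irreducible ordinary $L_k$--modules depend only on $N$ and $p$.
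\end{remark}

\section{Vertex operator algebras of type $A_l^{(1)}$ with levels $n-m$ defined by powers of determinants}

Let $m,n\in\N$ with $2m\le N$, and let $k=n-m$. Thus $q=1$ and $p=N+n-m$. The entries of the determinant
\[
D_m=\det(E_{i,N-m+j})_{1\le i,j\le m}
\]
commute with each other. Adamovi\'c \cite{A} proved that $D_m(-1)^n\mathbf 1$ is a singular vector in $V^k$. Denote by $V_{l,n}^{(m)}$ the quotient of $V^k$ by the ideal which this vector generates.

Let $R\subset U(\g)$ be the module generated by $D_m^n$ under the adjoint action, and let $R_0$ be its zero weight space. By \cite[Proposition 2.1]{AP}, the following are equivalent: $L(x)$ is a $V_{l,n}^{(m)}$--module; $RV(x)=0$; $R_0$ kills the highest weight vector $v$ of $V(x)$.

\begin{theorem}\label{t-det}
The module $L(x)$ is a $V_{l,n}^{(m)}$--module if and only if $\lambda_1(x)\ge N-m+1$. Explicitly, $x$ must have a strictly decreasing subsequence of length $N-m+1$, with integer differences, whose first and last entries differ by less than $N+n-m$.
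\end{theorem}
\noindent{\bf Proof:}
Put $s=N-m+1$, so that $2\le s\le p$. The condition $\lambda_1\ge s$ means $\lambda\ge(s,1^{m-1})$. By Corollary \ref{c-any}, its sufficiency needs to be checked only for one split vector $x=(s,\dots,1,z)$ of shape $(s,1^{m-1})$.

For this $x$, both $v$ and $v^*$ are invariant under the upper left subalgebra $\mathfrak{sl}_s$. So the linear form $r\mapsto v^*(rv)$ on $R$ is $\mathfrak{sl}_s$--invariant. The module $R$ is irreducible, with highest weight $(n^m,0^{N-2m},(-n)^m)$. By the interlacing rule, the highest weight $\nu$ of any of its $\mathfrak{gl}_s$--constituents has $\nu_1\ge n$ and $\nu_s\le-n$. No constituent is trivial for $\mathfrak{sl}_s$, so the form vanishes. Hence $R_0v=0$.

For the necessity we may assume that $x$ is split, with all blocks of length at most $N-m$. We must show that $RV(x)\ne0$. Put $\mathfrak p=\mathfrak l+\mathfrak u$. Since $L(x)\cong\mathcal W(x)$, comparison of characters shows that $V(x)$ is a generalized Verma module $U(\g)\otimes_{U(\mathfrak p)}E$. Its associated graded module is $S(\g/\mathfrak p)\otimes E$.

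The determinant $D'=\det(E_{N-m+i,j})_{1\le i,j\le m}$ is, up to sign, a Weyl group conjugate of $D_m$. So $(D')^n\in R$. The indices $i$ and $N-m+i$ lie in different blocks, so the diagonal entries of $D'$ lie in $\mathfrak u^-$. The image of $D'$ in $S(\g/\mathfrak p)$ contains their product, and is therefore non-zero. Hence $(D')^nv\ne0$. \qed

\medskip
For $m=2$ the singular vector is the vector $v_{l,n}$ of \cite[Theorem 4.1]{AP}, and we write $V_{l,n}$ for the quotient.

\begin{corollary}\label{c-AP}
Let $l\ge3$ and $n\in\N$. Then $L(x)$ is a $V_{l,n}$--module if and only if one entry of $x$ can be deleted so that the remaining vector $y$ satisfies
\[
y_i-y_{i+1}\in\N\quad(1\le i<l),\qquad y_1-y_l\le n+l-2 .
\]
The highest weights form $(l+1)\binom{n+l-2}{l-1}$ lines in $\mathfrak h^*$.
\end{corollary}

\begin{remark}
For $n=1$, deleting the first, the last or an inner entry gives the lines $t\omega_1$, $t\omega_l$ and $t\omega_i-(1+t)\omega_{i+1}$, where the $\omega_i$ are the fundamental weights. This is \cite[Theorem 5.7]{AP}. For $l=2$ the same rule describes the $3n$ lines of \cite[Theorem 6.6]{AP}, which are the weights of shape at least $(2,1)$.
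\end{remark}

\section{Associated varieties}

The associated variety $X_B$ of a vertex algebra $B$ is the maximal spectrum of $R_B=B/C_2(B)$. A point $\xi\in X_B$ gives a linear form $\chi_\xi$ on $B$ with
\[
\chi_\xi(\mathbf 1)=1,\qquad\chi_\xi(a_{-1}b)=\chi_\xi(a)\chi_\xi(b),\qquad\chi_\xi(a_{-n}b)=0\quad(n\ge2).
\]
Let $Q_\xi$ be the largest ideal of $B$ contained in $\ker\chi_\xi$. Then $\xi\in X_{B/I}$ if and only if $I\subset Q_\xi$.

We identify $X_{V^k}$ with $\g$. The variety of a quotient is closed and stable under $G=SL_N$. The variety of the algebra $\widetilde F$ in (\ref{wak}) is $\exp(\mathfrak u)\times(\mathfrak u^-+\mathfrak l)$, where $\mathfrak l$ is the variety of the Heisenberg and affine factors. By construction, $\Phi$ induces the moment map
\begin{equation}\label{moment}
(g,\eta)\longmapsto\operatorname{Ad}(g)\eta
\end{equation}
(cf.\ \cite{dBF} and \cite[\S2.2]{ADS}).

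For $\lambda\in\mathcal P$ let $\mathfrak l$ have blocks of sizes $\lambda_j$, and put
\[
\mathcal N_q=\{\eta\in\mathfrak l\mid\eta^q=0\},\qquad Y_\lambda=\overline{G\cdot(\mathfrak z+\mathcal N_q)} .
\]
This variety does not depend on the order of the blocks. It contains $\mathfrak z+\mathcal N_q+\mathfrak u$, because $\zeta+\eta+\mathfrak u$ is a single $\exp(\mathfrak u)$--orbit for $\eta\in\mathcal N_q$ and generic $\zeta\in\mathfrak z$.

\begin{lemma}\label{l-etale}
Let $\Phi:B\to B'$ be a homomorphism of vertex algebras, where $R_B$ and $R_{B'}$ are polynomial algebras in finitely many variables. Suppose that the induced map $X_{B'}\to X_B$ sends $\xi'$ to $\xi$ and has injective differential at $\xi'$. Then $\Phi(Q_\xi)\subset Q_{\xi'}$.
\end{lemma}
\noindent{\bf Proof:}
Put $\chi=\chi_{\xi'}$ and $\mathfrak m=\ker\chi$, and let $T$ be the translation operator. For $d\in\Z$ let $B'_d$ be the span of the vectors
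\begin{equation}\label{span}
c^1_{-n_1}\cdots c^e_{-n_e}b,\qquad e\ge0,\ \ c^i\in\mathfrak m,\ \ b\in B',\ \ n_i\ge1,\ \ \sum(2n_i-1)\ge d .
\end{equation}
Then $B'_d=B'$ for $d\le0$, and $B'_1=\mathfrak m$. We claim that
\begin{equation}\label{filt}
c_mB'_d\subset B'_{d-2m-1}\qquad(c\in\mathfrak m,\ m\in\Z).
\end{equation}
For $m<0$ this holds by definition. For $m\ge0$ use induction on $e$, the case $e=0$ being trivial. Since $B'=\C\mathbf 1+\mathfrak m$, the inductive hypothesis implies that the $m'$-th mode of an arbitrary element lowers the index of a shorter vector by at most $2m'+2$. The inductive step now follows from
\[
[c_m,c^1_{-n_1}]=\sum_{j\ge0}\binom mj(c_jc^1)_{m-n_1-j}.
\]

Let $\mathfrak m^{(2)}$ be the span of the vectors $u_{-1}v$ and $Tu$ with $u,v\in\mathfrak m$. It is the preimage in $B'$ of the square of the maximal ideal of $\xi'$. So the hypothesis on the differential gives
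\[
\mathfrak m=\Phi(\ker\chi_\xi)+\mathfrak m^{(2)}.
\]
The mode $(u_{-1}v)_{-n}$ is a sum of products of $u_i$ and $v_j$ with $i+j=-n-1$, and $(Tu)_{-n}=nu_{-n-1}$. By (\ref{filt}), $c_{-n}B'_d\subset B'_{d+2n}$ for $c\in\mathfrak m^{(2)}$. Modulo $B'_{d+1}$ we can therefore replace each $c^i$ in (\ref{span}) by an element of $\Phi(\ker\chi_\xi)$, and $b$ by $\chi(b)\mathbf 1$. Thus $B'_d\subset\Phi(B)+B'_{d+1}$, and so $B'=\Phi(B)+B'_d$ for all $d$.

Let $a\in Q_\xi$, $b\in B'$ and $m\in\Z$. Write $b=\Phi(b')+b''$ with $b''\in B'_{2m+2}$. By (\ref{filt}),
\[
\chi(\Phi(a)_mb)=\chi_\xi(a_mb')+\chi(\Phi(a)_mb'')=0 .
\]
Skew-symmetry and $\chi\circ T=0$ give $\chi(b_m\Phi(a))=0$. The vectors $b_m\Phi(a)$ span the ideal generated by the $T$--stable space $\Phi(Q_\xi)$ (cf.\ \cite[Proposition 4.5.6]{LL}). So this ideal lies in $Q_{\xi'}$. \qed

\medskip
The proof of the following lemma is given in Section \ref{s-nilp}.

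\begin{lemma}\label{l-nilp}
If $f\in X_{V^k/I}$ is nilpotent, then $f\in Y_\lambda$ for some $\lambda\in\mathcal P(I)$.
\end{lemma}

\begin{theorem}\label{t-var}
For every proper ideal $I$ of $V^k$,
\[
X_{V^k/I}=\bigcup_{\lambda\in\mathcal P(I)}Y_\lambda .
\]
In particular, if $N=ap+b$ with $0\le b<p$, then $X_{L_k}=Y_{(p^a,b)}$, and this variety is irreducible.
\end{theorem}
\noindent{\bf Proof:}
For $n\le p$, the variety of $L_{\kappa-n}(\mathfrak{sl}_n)$ is $\{\eta\mid\eta^q=0\}$, by \cite{Ar1}. So the variety of $F_\lambda$ contains the points $(1,\eta)$ with $\eta\in\mathfrak z+\mathcal N_q$. By (\ref{moment}) we get $Y_\lambda\subset X_{V^k/J_\lambda}$. This proves one inclusion.

Conversely, let $\xi\in X_{V^k/I}$ have Jordan decomposition $\zeta+f$. After conjugation, the centralizer of the semisimple part $\zeta$ is a block diagonal subalgebra $\mathfrak l$, and $f=\sum f_j$ with $f_j\in\mathfrak{sl}_{n_j}$. Since $\operatorname{ad}\xi$ is invertible on $\mathfrak u$, the map (\ref{moment}) has bijective differential at $\xi'=(1,\xi)$. Lemma \ref{l-etale} gives $\Phi(I)\subset Q_{\xi'}$.

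In any vertex algebra, the ideal $Q$ of a point is the common kernel of the forms $\chi\circ u$, where $u$ runs over products of modes. Now $\chi_{\xi'}$ is the tensor product of the forms on the factors of $\widetilde F$, and $Q_{\xi'}$ is stable under the modes of each factor. Since $\mathcal D$ and $\mathcal H$ are simple, it follows that $Q_{\xi'}$, and hence $I$, maps to zero in
\[
\mathcal D\otimes\mathcal H\otimes\bigotimes_j\bigl(V^{\kappa-n_j}(\mathfrak{sl}_{n_j})/Q_{f_j}\bigr).
\]

Lemma \ref{l-nilp}, applied to $\mathfrak{sl}_{n_j}$ and $Q_{f_j}$, gives partitions $\lambda^j$ of $n_j$ with $Q_{f_j}\subset J_{\lambda^j}$ and $f_j\in Y_{\lambda^j}$. For $n_j=1$ take $\lambda^j=(1)$. Let $\lambda$ be the union of the $\lambda^j$. Then $\xi\in Y_\lambda$.

Choose split vectors $x^j$ of shapes $\lambda^j$ such that $x=(x^1,\dots,x^e)$ is split. By Theorem \ref{t-ann}, $Q_{f_j}$ annihilates $L(x^j)$. So $I$ annihilates $\mathcal D\otimes\mathcal H_x\otimes\bigotimes L(x^j)$ and its subquotient $L(x)$. Hence $\lambda=\lambda(x)\in\mathcal P(I)$.

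The last assertion follows from Theorem \ref{t-simple}. \qed

\begin{remark}
For $q=1$ we obtain $X_{L_k}=\overline{G\cdot\mathfrak z}$, where $\mathfrak z$ is the centre of the Levi subalgebra with blocks $(p^a,b)$. This is the type $A$ case of \cite[Conjecture 2.4.1]{SYZ1}.
\end{remark}

\section{Proof of Lemma \ref{l-growth}}\label{s-growth}

Let $x=(y^1,\dots,y^e)$ be split of shape $\mu$. By the hypothesis and Theorem \ref{t-ann}, $L(x)$ is a $V^k/J_\lambda$--module. We claim that the weight preserving map
\[
(V^k/J_\lambda)\otimes V(x)\longrightarrow L(x),\qquad a\otimes v\longmapsto a_{-1}v,
\]
is surjective.

Let $L_{\le d}$ be spanned by the vectors obtained from $V(x)$ by applying at most $d$ negative modes of $\g$. For $a=u_1(-n_1)\cdots u_d(-n_d)\mathbf 1$, expand $Y(a,z)$ as a normally ordered product. A term containing non-negative modes has them on the right, so it maps $V(x)$ into $L_{\le d-1}$. Hence
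\[
a_{-1}v\equiv u_1(-n_1)\cdots u_d(-n_d)v\pmod{L_{\le d-1}},
\]
and the claim follows by induction on $d$.

Put $\rho^{(n)}=(n,\dots,1)$. The algebra $V^k/J_\lambda$ embeds in $F_\lambda$, whose character is given by (\ref{chW}) with the pieces $\rho^{(\lambda_j)}$. So we have, coefficientwise,
\begin{equation}\label{ineq}
\mathbf M\prod_j\Theta_{y^j}\ \le\ \mathbf M\prod_j\Theta_{\rho^{(\lambda_j)}}\prod_{\alpha\in\Delta_+}(1-e^{-\alpha})^{-1}.
\end{equation}
Substitute $e^{-\varepsilon}$ for each of $e^{-\alpha_0},\dots,e^{-\alpha_l}$, where $\varepsilon>0$. All the series converge. We find the asymptotics of $\Theta_y$ as $\varepsilon\to0$ by the method of Kac and Wakimoto \cite{KW}.

Let $y$ be a block of length $n$ satisfying (\ref{alcove}). Let $\mathsf Q$ and $\mathsf P$ be the root and weight lattices of $\mathfrak{sl}_n$. Writing $uy=wy+p\gamma$ and completing the square, we get, for a constant $c$,
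\[
\Theta_y(\varepsilon)=e^{c\varepsilon}\sum_{w\in S_n}\sgn(w)\sum_{\gamma\in\mathsf Q}
\exp\Bigl(-\frac{Npq\,\varepsilon}{2}\Bigl|\gamma+\frac{wy}p-\frac{\rho^{(n)}}{qN}\Bigr|^2\Bigr).
\]
By Poisson summation, the double sum is a non-zero constant times
\[
\varepsilon^{-\frac{n-1}2}\sum_{\nu\in\mathsf P}\exp\Bigl(-\frac{2\pi^2|\nu|^2}{Npq\,\varepsilon}\Bigr)\,
e^{-2\pi i(\nu,\rho^{(n)})/qN}\sum_{w\in S_n}\sgn(w)\,e^{2\pi i(\nu,wy)/p}.
\]
Only regular $\nu$ contribute. The shortest ones form the orbit of $\rho^{(n)}$, and $|\rho^{(n)}|^2=(n^3-n)/12$. By Weyl's denominator formula their total coefficient is
\[
\prod_{1\le i<j\le n}4\sin\frac{\pi(y_i-y_j)}p\,\sin\frac{\pi(j-i)}{qN}\ne0 .
\]
Therefore
\[
\lim_{\varepsilon\to0}\varepsilon\log|\Theta_y(\varepsilon)|=-\frac{\pi^2(n^3-n)}{6Npq}.
\]

Now divide the specialization of (\ref{ineq}) by the positive number $\mathbf M(\varepsilon)$. The product over $\Delta_+$ grows only like a power of $1/\varepsilon$. Passing to the limit gives $\sum(\mu_j^3-\mu_j)\ge\sum(\lambda_j^3-\lambda_j)$. Both partitions have sum $N$, and the lemma follows. \qed

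\section{Proof of Lemma \ref{l-nilp}}\label{s-nilp}

Let $\nu$ be the Jordan type of $f$. Cut $\{1,\dots,N\}$ into intervals of lengths $\nu_j$. We may assume that $f$ is a principal nilpotent element of the corresponding block diagonal subalgebra. Let $S_\nu$, $\rho_\nu$ and $\mathfrak z_\nu$ be the Weyl group, the Weyl vector and the centre of this subalgebra. Call $y\in\C^N$ \emph{antidominant} if $y_i-y_j\notin\N$ whenever $i<j$ lie in the same interval.

We first show that $Z(I)$ contains an antidominant vector. Suppose that it does not.

Let $\Omega$ be the lattice $(\frac1q\Z)^N$ modulo constant vectors. For $y\in\Omega$ the function $c_y$ is supported on $\{x\in\Omega\mid |x|\ge|y|\}$. So arbitrary integer combinations of the $c_y$ are well defined functions on $\Omega$. Let $\mathcal K$ be the group of such combinations of the $c_y$ with $y\in Z(I)\cap\Omega$. Write
\[
\ch V^k/I=\sum_xc(x)\ch M(x).
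\]
Then $c\in\mathcal K$, because $I$ annihilates all subquotients of $V^k/I$.

The maps $\pi$ and $s_i$ act on functions on $\Omega$. An elementary move $\sigma$ identifies the positive integral roots of $y$ and of $\sigma y$. Since the formula of \cite{KT} depends only on these, $\sigma c_y=c_{\sigma y}$. If $y_i-y_{i+1}\in\N$, then $\ch L(y)$ is $s_i$--invariant, so $s_ic_y=-c_y$. In the remaining case, Lemma \ref{l-twist}(2) shows that $s_ic_y$ is a combination of functions $c_{y'}$ with $\Ann(y')\supset\Ann(y)$ and $|y'|\ge|y|$. Hence $\mathcal K$ is stable under $\pi^{\pm1}$ and $S_N$, and therefore under the translations by $\kappa\Z^N$.

Let $y\in Z(I)\cap\Omega$. By elementary moves in $S_\nu$ we can group the entries of each interval by their classes modulo $\Z$. The resulting vector $y'$ is not antidominant, so $y'_i-y'_{i+1}\in\N$ for some $s_i\in S_\nu$. Thus $\sum_{w\in S_\nu}w$ kills $c_{y'}$ and $c_y$. So it kills all of $\mathcal K$, and in particular the translates of $c$. This gives
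\begin{equation}\label{cancel}
\sum_{w\in S_\nu}c(wx+\kappa\rho)=0\qquad\text{for all } x\in\Omega .
\end{equation}

Let $H_f$ be the Drinfeld--Sokolov reduction \cite{KRW}, applied to graded modules of level $k$ on which the non-negative modes of $\g$ act locally finitely. We use three facts from \cite[Section 4]{Ar1} and \cite{KRW}.
\begin{enumerate}
\item $H_f$ is exact and commutes with direct limits.
\item $H_f(V^k/I)\ne0$ if and only if $f\in X_{V^k/I}$.
\item Let $N(y)$ be the module induced from a finite-dimensional $V(y)$. The trace of $t^{L(0)}e^h$, for $h\in\mathfrak z_\nu$, on its reduction is
\[
\ch H_f(N(y))=\ch H_f(V^k)\cdot t^{(|y|^2-|\rho|^2)/2\kappa}\operatorname{tr}_{V(y)}(t^{-\rho_\nu}e^h).
\]
\end{enumerate}

The lowest power of $t$ in (3) tends to infinity with $|y|$. Every subquotient $M$ of a module $N(y')$ has an exhaustive increasing filtration by quotients of modules $N(y)$. By (1), a fixed graded component of $H_f(M)$ therefore vanishes as soon as all conformal weights of $M$ are large enough. Using local composition series, we conclude that the character of this component is a linear function of finitely many multiplicities $[M:L(y)]$.

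The function $c$ is skew under $S_N$, so $\ch V^k/I=\sum c(y)\ch N(y)$, where $y$ runs over the strictly decreasing integer vectors. By the previous paragraph,
\[
\ch H_f(V^k/I)=\sum c(y)\ch H_f(N(y)).
\]
The Weyl denominator of $\g$ does not vanish identically at $t^{-\rho_\nu}e^h$, since no root vanishes on both $\rho_\nu$ and $\mathfrak z_\nu$. By (3) and Weyl's character formula, $\ch H_f(V^k/I)$ equals, up to a non-zero factor,
\[
\sum_{x\in\Omega}c(x)\,t^{|x|^2/2\kappa-(x,\rho_\nu)}e^{(x,h)} .
\]
Replace $x$ by $x+\kappa\rho$. Up to a monomial, the sum becomes
\[
\sum_{x\in\Omega}c(x+\kappa\rho)\,t^{|x|^2/2\kappa+(x,\rho-\rho_\nu)}e^{(x,h)} .
\]
The group $S_\nu$ fixes $\rho-\rho_\nu$ and $h$, so this sum vanishes by (\ref{cancel}). This contradicts (2).

So there is an antidominant $y\in Z(I)$. Put $\lambda=\lambda(y)$, which lies in $\mathcal P(I)$. The entries of an admissible set lie in at most $q$ classes modulo $\Z$, and within one class they decrease strictly. An admissible set therefore meets each interval in at most $q$ elements. Hence, for all $j$,
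\begin{equation}\label{dom}
\lambda_1+\dots+\lambda_j\le\sum_i\min(\nu_i,jq)=\nu^t_1+\dots+\nu^t_{jq}.
\end{equation}

Divide each part of $\lambda$ into $q$ non-negative parts which differ by at most one, and let $\eta$ be the resulting partition. The nilradical of the corresponding parabolic subalgebra lies in $\mathcal N_q+\mathfrak u\subset Y_\lambda$. Its Richardson orbit has Jordan type $\eta^t$. So it remains to prove that $\nu\le\eta^t$.

Write $u_+=\max(u,0)$. For $r\in\N$, inequality (\ref{dom}) gives
\[
\sum_i(\eta_i-r)_+=\sum_i(\lambda_i-qr)_+=\max_{j\ge0}\,(\lambda_1+\dots+\lambda_j-jqr)\le\sum_i(\nu^t_i-r)_+ .
\]
The left side is $N-(\eta^t_1+\dots+\eta^t_r)$, and the right side is $N-(\nu_1+\dots+\nu_r)$. Thus $\nu\le\eta^t$, and $f\in Y_\lambda$. \qed

\section{Conclusions}

At level $-l-1+p/q$, only finitely many ideals of $V^k$ occur as annihilators of irreducible highest weight modules. They are the Wakimoto kernels $J_\lambda$, and the shape of the highest weight tells which one occurs. For any quotient $V^k/I$, the irreducible modules in the category $\mathcal O$ and the associated variety are both determined by the finite set $\mathcal P(I)$. To find this set it is enough to test one module of each shape.

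We found $\mathcal P(I)$ for the maximal ideal at every level, and for all the determinantal ideals of type $A$ from \cite{A}. The lines of highest weights in \cite{AP} are the weights of shape at least $(l,1)$.

We have not decided whether $J_\lambda\subset J_\mu$ is possible for incomparable partitions; Lemma \ref{l-growth} gives only a necessary condition. Outside type $A$ there are finite left cells other than $\{1\}$, so the proof of Proposition \ref{p-split} does not carry over as it stands.

\end{document}
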